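\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage,mathtools}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\Xord}{X^{\mathrm{ord}}}
\newcommand{\htimes}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\ge}{\geqslant}
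\renewcommand{\le}{\leqslant}

\numberwithin{equation}{section}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\title{Non-vanishing of Almost All Balanced Triple Product $L$-values in Level Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a weight 2 newform whose level is exactly divisible by 2. Among the roughly $k^2/288$ pairs of newforms $f_1,f_2$ of weight $k$ and level 2 for which $g\times f_1\times f_2$ has root number $+1$, we show that all but $O(k)$ have non-zero central $L$-value. With any other prime in place of 2, we obtain an explicit positive proportion.
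\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the theorems}

Let $p$ be a prime, and let $g$ be a cuspidal newform of weight 2 and level $\Gamma_0(pM)$, with $p\nmid M$. For instance, $g$ may correspond to any elliptic curve over $\QQ$ with multiplicative reduction at $p$. Given two newforms $f_1,f_2$ of the same even weight $k\ge4$ and level $\Gamma_0(p)$, we have the triple product $L$-function $L(s,g\times f_1\times f_2)$, of degree 8, which we normalise to have its centre at $s=\frac12$. The weights $(2,k,k)$ are \emph{balanced}. When the root number is $+1$, the central value is governed by a period on the definite quaternion algebra of discriminant $p$, of the kind studied by Gross--Kudla \cite{GK} and B\"ocherer--Schulze-Pillot \cite{BS}.

Let $\cP_k$ be the set of ordered pairs $(f_1,f_2)$ for which the root number is $+1$. Then (see \S\ref{sect:signs})
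\[ \#\cP_k=\frac{(p-1)^2}{288}\,k^2+O(k). \]
The ``minimalist conjecture'' for this family predicts that the central value is non-zero for $100\%$ of these pairs as $k\to\infty$. We prove this for $p=2$, in each individual weight. Implied constants depend only on $g$ and $p$.

\begin{maintheorem}\label{thm:A}
If $p=2$, then
\[ \#\left\{(f_1,f_2)\in\cP_k : L(\tfrac12,g\times f_1\times f_2)=0\right\}=O(k). \]
\end{maintheorem}

The bound cannot be improved in general. If $a_2(g)=1$ and the central $L$-value of $g$ is zero, then each diagonal pair $(f,f)$ lies in $\cP_k$ and gives a central zero, because $L(s,g\times f\times f)=L(s,g)L(s,g\times\operatorname{ad}f)$.

For odd $p$ we do not reach $100\%$, but the same argument gives the following.

\begin{maintheorem}\label{thm:B}
Let $c_3=\frac14$, and $c_p=144/(p^2-1)^2$ for $p\ge5$. If $p$ is odd, then $L(\frac12,g\times f_1\times f_2)\ne0$ for at least $c_p\,\#\cP_k-O(k)$ of the pairs in $\cP_k$.
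\end{maintheorem}

Both results come from one $p$-adic function, which controls the central values in all weights at once. Let $\TT$ be the Hecke algebra acting on the completed cohomology of $\PGL_2$ of tame level one (see \S\ref{sect:completed}). Eigenforms of level 1 or $\Gamma_0(p)$, of any weight and slope, define points of $\TT$.

\begin{maintheorem}\label{thm:C}
There is an element $\Phi\in(\TT\htimes\TT)[1/p]$ with the following properties.
\begin{enumerate}[(i)]
\item We have $\Phi(f_1,f_2)\ne0$ for some cuspidal eigenforms $f_1,f_2$ of level one.
\item If $k\ge4$, $(f_1,f_2)\in\cP_k$ and $\Phi(f_1,f_2)\ne0$, then $L(\frac12,g\times f_1\times f_2)\ne0$.
\end{enumerate}
\end{maintheorem}

We define $\Phi$ by summing residues of $p$-adic modular forms over the supersingular points, with weights given by the Jacquet--Langlands transfer of $g$. Its shape is that of a $p$-adic $L$-function for the region where the weight of $g$ dominates, so the pairs in $\cP_k$ are far outside its natural range of interpolation. However, since all three forms are Steinberg at $p$, we can compare the two ends of each supersingular annulus of $X_0(p)$. This expresses $\Phi(f_1,f_2)$ in terms of periods on the definite quaternion algebra (Theorem \ref{thm:recip}).

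To count the zeros of $\Phi$, we let it act on the tensor square of completed homology. For $p=2$, this module is torsion-free of rank \emph{one} over an Iwasawa algebra without zero-divisors. Hence any non-zero endomorphism has torsion cokernel, and we show in \S\ref{sect:count} that a torsion module accounts for only $O(k)$ pairs of weight $k$.

\subsection{Relation to earlier work}

Feigon and Whitehouse \cite{FW} found exact averages of balanced central values with one form fixed. In weight 2 and prime level $N$, they deduced non-vanishing for $\gg N^{3/4-\varepsilon}$ of the roughly $N^2$ pairs; Guan \cite{Guan} treats higher weights. Non-vanishing results in the weight aspect for other families of triple products, also based on moments, are due to Sugiyama--Tsuzuki \cite{SuT} and Huang \cite{Huang}, among others. We do not know of a density-one or positive-proportion theorem in the literature for the family considered here. In degree two, Jin \cite{Jin} has recently proved by a 2-adic argument, using forms of half-integral weight, that the central value is non-zero for every level one eigenform of root number $+1$.

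The construction of $\Phi$ follows the pattern of the triple product $p$-adic $L$-functions of Harris--Tilouine \cite{HT} and Darmon--Rotger \cite{DR}. The observation that the non-dominant forms may vary over a whole deformation space is due to Loeffler \cite{Loe}. Our evaluation of $\Phi$ uses Besser's double index \cite{Bes}, and the two cocycles that Coleman \cite{Col94} attached to a form which is new at $p$.

The use of torsion Iwasawa modules to bound numbers of automorphic forms is due to Calegari--Emerton \cite{CE} and, in the weight aspect, to Marshall \cite{Mar}. For odd $p$, the estimate we need is a theorem of Fu \cite{Fu}. Since the prime 2 is essential for us, we give a short proof valid for all $p$.

\subsection{Potential generalisations}

For general $p$ the ring $\TT\htimes\TT$ has several irreducible components, and we show only that $\Phi$ is non-zero on one of them. To extend Theorem \ref{thm:A}, one would want to prove this on every component. It would also be interesting to allow $g$ of higher weight. Such a form is not ordinary at $p$, so one should expect the analogue of $\Phi$ to be unbounded.

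\section{Notation and conventions}

We fix an isomorphism $\CC\cong\Qpb$. We work over a finite extension $L/\Qp$ containing the coefficients of $g$, which we enlarge without comment when other eigenforms, or points of curves, are involved.

\subsection{Root numbers}\label{sect:signs}

For a newform $f$ of weight $k$ and trivial character whose level is exactly divisible by $p$, put
\[ s(f)=a_p(f)/p^{k/2-1}\in\{\pm1\}. \]
The Atkin--Lehner eigenvalue of $f$ at $p$ is $-s(f)$. The local root number of $g\times f_1\times f_2$ is $-1$ at $\infty$, it is $-s(g)s(f_1)s(f_2)$ at $p$, and it is $+1$ at all other primes, since $f_1$ is unramified there \cite{Pra,GK}. Hence
\[ (f_1,f_2)\in\cP_k\iff s(g)s(f_1)s(f_2)=1. \]
By the trace formula, each value of $s(f)$ occurs for $(p-1)k/24+O(1)$ newforms of weight $k$ and level $p$. This gives the size of $\cP_k$.

\subsection{Modular curves}\label{sect:curves}

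We recall some standard geometry; see \cite{Katz73,KM,Col94}. Fix a multiple $n\ge5$ of $M$ which is prime to $p$. Let $X=X_1(n)$, let $X_p$ be the curve of level $\Gamma_1(n)\cap\Gamma_0(p)$, and let $\pi:X_p\to X$ be the forgetful map. We regard these as rigid spaces over $L$.

Let $\Sigma$ be the set of supersingular points of the special fibre of $X$, and write $e'$ for the image of $e\in\Sigma$ under Frobenius. Let $D_e\subset X$ be the residue disc of $e$, and let $\Xord$ be the complement of these discs. Each $A_e=\pi^{-1}(D_e)$ is an open annulus.

The canonical subgroup gives a section of $\pi$ over a strict neighbourhood of $\Xord$. This identifies a thin annulus at the boundary of $D_e$ with one end of $A_e$, which we call the \emph{outer end}. We orient $A_e$ so that a parameter $u$ of $D_e$ has $\Res(du/u)=1$ on this end. We shall use two maps.
\begin{itemize}
\item The Atkin--Lehner automorphism $w$ of $X_p$ maps $A_e$ isomorphically to $A_{e'}$, reversing orientations.
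\item The Frobenius lift $\varphi=\pi\circ w$, defined on a strict neighbourhood of $\Xord$, maps the outer end of $A_e$ to that of $A_{e'}$ with degree $p$.
\end{itemize}

Put $r=k-2$. Let $\cH$ be the $r$-th symmetric power of the relative de Rham cohomology of the universal elliptic curve, canonically extended over the cusps. It has a connection $\nabla$, and a horizontal pairing $\langle\ ,\ \rangle$, which is symmetric since $r$ is even. On $D_e$ it has a basis of horizontal sections. Their span $\cH_e$ is the $r$-th symmetric power of the crystalline cohomology of the elliptic curve at $e$.

We let $w^*$ and $\varphi^*$ act on $\cH$ through pullback along the universal $p$-isogeny, multiplied by $p^{-r/2}$, so that they preserve the pairing. They induce the same operator on $\bigoplus_e\cH_e$. This operator has finite order, since $(w^*)^2$ is a diamond operator.

On the Tate curve there is a basis $\omega,\eta$ of de Rham cohomology with $\nabla\omega=\eta\frac{dq}q$, $\nabla\eta=0$ and $\langle\omega^r,\eta^r\rangle=1$. A cusp form $h$ of weight $k$ gives a section $\omega_h=h(q)\,\omega^r\frac{dq}q$ of $\cH\otimes\Omega^1$. If $h$ has trivial character, then
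\begin{equation}\label{eq:frob}
\varphi^*\omega_h=p^{k/2}\,h(q^p)\,\omega^r\tfrac{dq}q .
\end{equation}

\subsection{$p$-adic modular forms}\label{sect:padic}

We refer to \cite{Serre,Katz75} for the following facts. A $p$-adic modular form of tame level $n$ and weight 0 is a function on $\Xord$, and one of weight 2 is a differential on $\Xord$ with at most simple poles at the cusps. These spaces are normed by the supremum of the $q$-expansion coefficients.

For $h=\sum a_mq^m$, put $h^\flat=\sum_{p\nmid m}a_mq^m$ and $Uh=\sum a_{pm}q^m$. We call $h$ \emph{depleted} if $h=h^\flat$. Let $\theta=q\frac d{dq}$. If $h$ is a depleted $p$-adic modular form of weight $k$, then $\theta^ih$ is one of weight $k+2i$, for every $i\in\ZZ$.

Let $V_0$ be the space of $p$-adic modular forms of weight 0 and tame level \emph{one}, that is, of functions on the ordinary locus of the $j$-line. Let $V\subset V_0$ be the depleted subspace. For a cusp form $f$ of weight $k$ and level 1 or $\Gamma_0(p)$, we put
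\[ f^\natural=\theta^{-k/2}f^\flat=\sum_{p\nmid m}a_m(f)\,m^{-k/2}q^m\in V. \]

\begin{lemma}\label{lem:dense}
The forms $f^\natural$, for $f$ a cusp form of level one and any weight, are dense in $V$.
\end{lemma}

\begin{proof}
Let $E$ be the Eisenstein series $E_{p-1}$ if $p\ge5$, and $E_4$ if $p\le3$, so that $E\equiv1\bmod p$. The weight 0 quotients $h/E^a$, with $h$ classical of level one, are dense in $V_0$. (For $p\le3$, we have $V_0=L\langle1/j\rangle$ and $1/j=\Delta/E_4^3$.)

Multiplying by suitable powers of $E$, we see that any $\xi\in V$ is a limit of level one forms $h_i$ whose weights $k_i$ are divisible by $2(p-1)p^i$ and by the weight of $E$. The constant terms of the $h_i$ tend to 0. After subtracting multiples of powers of $E$, we may therefore suppose the $h_i$ cuspidal. Since $m^{-k_i/2}\to1$ uniformly for $p\nmid m$, we get $h_i^\natural\to\xi^\flat=\xi$.
\end{proof}

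\subsection{Quaternionic periods}\label{sect:periods}

Let $B$ be the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$. Deuring's correspondence identifies functions on $\Sigma$, and elements of $\bigoplus_e\cH_e$, with automorphic forms on $B^\times$ of weight $\Sym^0$ and $\Sym^r$ respectively. These identifications respect the Hecke operators away from $np$.

The new vector in the Jacquet--Langlands transfer of $g$ is a non-constant function on the supersingular points of $X_0(M)$. If $M>1$, it is not a function of the $j$-invariant alone, since $g$ is new. We write $c:\Sigma\to L$ for its pullback. Frobenius acts on $\Sigma$ through a uniformiser of $B_p$, so
\begin{equation}\label{eq:c}
c(e')=s(g)\,c(e).
\end{equation}

\begin{definition}
For $v_1,v_2\in\bigoplus_e\cH_e$, we put $P(v_1,v_2)=\sum_{e\in\Sigma}c(e)\langle v_{1,e},v_{2,e}\rangle$.
\end{definition}

\begin{proposition}\label{prop:HK}
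Suppose that $v_i$ has the same Hecke and diamond eigenvalues as $f_i$ away from $np$, for $i=1,2$. If $P(v_1,v_2)\ne0$, then $L(\frac12,g\times f_1\times f_2)\ne0$.
\end{proposition}

\begin{proof}
By strong multiplicity one, the coordinates of $v_i$ lie in the Jacquet--Langlands transfer of $f_i$. So $P(v_1,v_2)$ is a finite sum of integrals $\int\phi\phi_1\phi_2$ over the adelic quotient of $B^\times/\QQ^\times$, with $\phi,\phi_1,\phi_2$ in the transfers of $g,f_1,f_2$. Harris and Kudla \cite{HK} proved that the central value is non-zero as soon as one such integral is non-zero.
\end{proof}

\section{A residue pairing}

\subsection{Supersingular residues}

Modulo any power of $p$, an integral differential on $\Xord$ has a Laurent expansion at each $e\in\Sigma$. Passing to the limit gives a bounded functional $\Res_e$ on $p$-adic modular forms of weight 2. It kills exact differentials, and on overconvergent differentials it equals the residue on the outer end of $A_e$. We put
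\[ \Res_c=\sum_{e\in\Sigma}c(e)\Res_e . \]

\begin{lemma}\label{lem:res}
Let $\alpha=h(q)\frac{dq}q$, where $h$ is a $p$-adic modular form of weight 2.
\begin{enumerate}[(i)]
\item If $h$ is depleted, then $\Res_c(\alpha)=0$.
\item We have $\Res_c(\varphi^*\alpha)=p\,s(g)\Res_c(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $\alpha=d(\theta^{-1}h)$. In (ii) we may assume by continuity that $\alpha$ is overconvergent. Then $\Res_e(\varphi^*\alpha)=p\Res_{e'}(\alpha)$, and we apply \eqref{eq:c}.
\end{proof}

\begin{definition}
For $\xi_1,\xi_2\in V_0$, we put $\{\xi_1,\xi_2\}=\Res_c\bigl(\xi_1(q)\,d(\xi_2(q^M))\bigr)$.
\end{definition}

This is a bounded bilinear form on $V_0$.

\subsection{Non-vanishing of the pairing}

\begin{proposition}\label{prop:nonzero}
The pairing $\{\ ,\ \}$ is not identically zero on $V\times V$.
\end{proposition}

\begin{proof}
Suppose it is. For $\xi_1,\xi_2\in V_0$, write $\xi_i=\xi_i^\flat+\varphi^*U\xi_i$ and expand. The cross terms are depleted, so Lemma \ref{lem:res} gives
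\[ \{\xi_1,\xi_2\}=p\,s(g)\,\{U\xi_1,U\xi_2\}. \]
Since $U$ has norm $\le1$, iterating this shows that the pairing is zero on $V_0\times V_0$.

Write $j'=j(q^M)$. If $x,t\in\Qpb$ are integral and reduce to supersingular $j$-invariants, then $1/(j-x)$ and $1/(j-t)$ lie in $V_0$. Hence
\[ \Res_c\left(\frac1{j-x}\,d\Bigl(\frac1{j'-t}\Bigr)\right)=0. \]
This differential is algebraic, so $\Res_e$ is the sum of its ordinary residues in $D_e$. Extend $c$ to a function on $\bigcup D_e$ which is constant on each disc. For $x$ and $t$ in general position, we obtain
\begin{equation}\label{eq:alg}
\sum_{j(P)=x}c(P)\,\frac{(dj'/dj)(P)}{(j'(P)-t)^2}
=\sum_{j'(Q)=t}c(Q)\,\frac{(dj/dj')(Q)}{(j(Q)-x)^2}.
\end{equation}
If $M=1$, this says that $c$ takes the same value above $x$ as above $t$. This is absurd, since $c$ is non-constant.

Suppose $M>1$, and let $x$ vary near a general point $x_0$ of a supersingular disc. Let $y_1(x),\dots,y_d(x)$ be the roots of the modular equation of level $M$. These are distinct non-constant analytic functions of $x$, and they index the points of $X_0(M)$ above $x$. Let $c_1,\dots,c_d$ be the values of $c$ at these points. By \eqref{eq:alg}, for infinitely many fixed $t$, the sum
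\[ \Psi_t=\sum_{i=1}^d c_i\,\frac{dy_i/dx}{(y_i-t)^2} \]
is a rational function of $x$.

Let $\sigma$ be an element of the Galois group of $\Qpb(x,y_1,\dots,y_d)$ over $\Qpb(x)$. It permutes the $y_i$, commutes with $d/dx$, and fixes $\Psi_t$. So
\[ \sum_{i=1}^d\bigl(c_i-c_{\sigma^{-1}(i)}\bigr)\frac{dy_i/dx}{(y_i-t)^2}=0 \]
for infinitely many $t$, and thus identically in $t$. The poles $t=y_i$ are distinct, so $c_i=c_{\sigma^{-1}(i)}$ for every $i$. The modular equation is irreducible, so all the $c_i$ are equal.

Since $j$ is finite and flat on the integral model of $X$, every point of $\Sigma$ above the reduction of $x_0$ is the reduction of a point above $x_0$. The supersingular disc containing $x_0$ was arbitrary, so $c$ is a function of the $j$-invariant alone. This contradicts \S\ref{sect:periods}.
\end{proof}

\section{An explicit reciprocity law}

In this section we fix $(f_1,f_2)\in\cP_k$. We write $s_i=s(f_i)$, and
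\[ h_1=f_1(q),\qquad h_2=f_2(q^M),\qquad \omega_i=\omega_{h_i}. \]
The $\omega_i$ are sections of $\cH\otimes\Omega^1$ on all of $X_p$, with $w^*\omega_i=-s_i\omega_i$. Since $h_i$ has $U$-eigenvalue $s_ip^{k/2-1}$, equation \eqref{eq:frob} gives
\begin{equation}\label{eq:deplete}
\omega_{h_i^\flat}=\left(1-\tfrac{s_i}p\varphi^*\right)\omega_i
\end{equation}
on a strict neighbourhood of $\Xord$.

\subsection{Double indices}

Fix a branch of the $p$-adic logarithm. Let $A$ be either $A_e$ or its outer end, and let $u$ be a parameter on $A$ compatible with the orientation. A \emph{logarithmic section} on $A$ is an element of $\cH_e\otimes(\cO(A)\oplus L\log u)$. Every section of $\cH\otimes\Omega^1$ on $A$ has a logarithmic primitive, which is unique up to $\cH_e$.

Following Besser \cite{Bes}, we let $\ind$ be the unique antisymmetric bilinear form on logarithmic sections such that
\[ \ind(F,F')=\Res\langle F,\nabla F'\rangle\quad\text{if }F\in\cH_e\otimes\cO(A), \]
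and $\ind(v\log u,v'\log u)=0$ for $v,v'\in\cH_e$.

A map of annuli of degree $m\in\ZZ$ multiplies residues by $m$. It pulls back $\log u$ to a function $\ell=m\log u+(\text{analytic})$. Since the pairing on $\cH_e$ is symmetric, we have $\ind(v\ell,v'\ell)=0$. So such a map multiplies $\ind$ by $m$. In particular, $\ind$ is independent of $u$, and is unchanged by restriction to the outer end.

\begin{definition}
For families $F=(F_e)$ and $F'=(F'_e)$ of logarithmic sections, we put
\[ \cI(F,F')=\sum_{e\in\Sigma}c(e)\ind(F_e,F'_e). \]
\end{definition}

From \S\ref{sect:curves} and \eqref{eq:c} we obtain
\begin{equation}\label{eq:sym}
\cI(\varphi^*F,\varphi^*F')=p\,s(g)\,\cI(F,F'),\qquad
\cI(w^*F,w^*F')=-s(g)\,\cI(F,F').
\end{equation}
The first identity concerns sections on the outer ends, and the second concerns sections on the whole annuli.

\subsection{Primitives}

The following lemma is standard; cf.~\cite{Col96} and \cite[\S3.8]{BDP}.

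\begin{lemma}\label{lem:prim}
There is a unique overconvergent section $F_i^\flat$ of $\cH$ with depleted $q$-expansion such that $\nabla F_i^\flat=\omega_{h_i^\flat}$. The coefficient of $\eta^r$ in its $q$-expansion is $r!\,\theta^{1-k}h_i^\flat$.
\end{lemma}

\begin{proof}
The trace along $\varphi$ gives a left inverse $\psi$ of $\varphi^*$ on the overconvergent de Rham complex of $\cH$, with logarithmic poles at the cusps. Its kernel consists of the depleted sections. The $H^1$ of this complex is finite-dimensional, so $\psi$ acts on it bijectively. Hence $\omega_{h_i^\flat}=\nabla F$ for some overconvergent $F$, and we take $F_i^\flat=F-\varphi^*\psi F$.

If $F_i^\flat=\sum_{\nu=0}^r b_\nu\,\omega^{r-\nu}\eta^\nu$, then $\theta b_0=h_i^\flat$ and $\theta b_\nu=-(r-\nu+1)b_{\nu-1}$. As $\theta$ is invertible on depleted series, this gives both the uniqueness and the formula for $b_r$.
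\end{proof}

\begin{lemma}\label{lem:logprim}
There is a unique family $F_i$ of logarithmic sections on the annuli $A_e$ such that $\nabla F_i=\omega_i$, and such that
\[ \left(1-\tfrac{s_i}p\varphi^*\right)F_i=F_i^\flat \]
on the outer ends. The elements
\[ \rho_i=(\Res_{A_e}\omega_i)_{e\in\Sigma},\qquad \kappa_i=F_i+s_i\,w^*F_i \]
lie in $\bigoplus_e\cH_e$, and have the same Hecke and diamond eigenvalues as $f_i$ away from $np$.
\end{lemma}

\begin{proof}
By \eqref{eq:deplete}, any logarithmic primitive of $\omega_i$ satisfies the displayed equation up to an element of $\bigoplus_e\cH_e$. On this space $\varphi^*$ has finite order, so $1-\frac{s_i}p\varphi^*$ is invertible. This gives the existence and uniqueness of $F_i$. Since $w^*\omega_i=-s_i\omega_i$, the section $\kappa_i$ is horizontal.

The Hecke correspondences away from $np$ are \'etale over the supersingular points, so they induce isomorphisms between the annuli $A_e$ which preserve the outer ends. They commute with $\nabla$, $\varphi^*$, $\psi$, $w^*$ and residues, and so do the diamond operators. The two uniqueness statements now show that $F_i^\flat$, and then $F_i$, have the same eigenvalues as $\omega_i$. Hence so do $\rho_i$ and $\kappa_i$.
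\end{proof}

\subsection{The formula}

\begin{theorem}\label{thm:recip}
For $(f_1,f_2)\in\cP_k$, we have
\[ \{f_1^\natural,f_2^\natural\}=\frac{(-1)^{r/2}M^{k/2}}{2\cdot r!}\left(1-\frac1p\right)\Bigl(P(\kappa_1,\rho_2)-P(\rho_1,\kappa_2)\Bigr). \]
In particular, if $\{f_1^\natural,f_2^\natural\}\ne0$, then $L(\frac12,g\times f_1\times f_2)\ne0$.
\end{theorem}

\begin{proof}
We have $f_2^\natural(q^M)=M^{k/2}\theta^{-k/2}h_2^\flat$. If $a+b=-k$, then $\theta^ah_1^\flat\cdot\theta^bh_2^\flat$ is a function on $\Xord$, so $\Res_c$ kills its differential. Integrating by parts $r/2$ times, and using Lemma \ref{lem:prim}, we find
\begin{equation}\label{eq:step1}
\{f_1^\natural,f_2^\natural\}=(-1)^{r/2}M^{k/2}\Res_c\left(\theta^{1-k}h_1^\flat\cdot h_2^\flat\,\tfrac{dq}q\right)
=\frac{(-1)^{r/2}M^{k/2}}{r!}\,\cI(F_1^\flat,F_2^\flat).
\end{equation}

Next we remove the depletions. We have $\cI(F_1^\flat,\varphi^*F_2)=\Res_c\langle F_1^\flat,\varphi^*\omega_2\rangle$. The $q$-expansion of this differential is a depleted series times a series in $q^p$, so it is depleted. By Lemma \ref{lem:res}, we get $\cI(F_1^\flat,\varphi^*F_2)=0$. In the same way, $\cI(\varphi^*F_1,F_2^\flat)=0$. Using \eqref{eq:sym}, we deduce
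\begin{equation}\label{eq:step2}
\begin{aligned}
\cI(F_1^\flat,F_2^\flat)=\cI(F_1^\flat,F_2)
&=\cI(F_1,F_2)-\tfrac{s_1}p\,\cI(\varphi^*F_1,F_2)\\
&=\cI(F_1,F_2)-\tfrac{s_1s_2}{p^2}\,\cI(\varphi^*F_1,\varphi^*F_2)
=\left(1-\tfrac1p\right)\cI(F_1,F_2),
\end{aligned}
\end{equation}
because $s_1s_2s(g)=1$.

Finally we compare the two ends of the annuli. Put $F_i'=-s_iw^*F_i=F_i-\kappa_i$, which is another primitive of $\omega_i$. By \eqref{eq:sym} and the same sign condition, $\cI(F_1',F_2')=-\cI(F_1,F_2)$. Therefore
\begin{equation}\label{eq:step3}
\begin{aligned}
2\,\cI(F_1,F_2)&=\cI(F_1,F_2)-\cI(F_1',F_2')\\
&=\cI(\kappa_1,F_2)+\cI(F_1',\kappa_2)=P(\kappa_1,\rho_2)-P(\rho_1,\kappa_2).
\end{aligned}
\end{equation}
Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} gives the formula. The last assertion follows from Lemma \ref{lem:logprim} and Proposition \ref{prop:HK}.
\end{proof}

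\begin{rmk}
Up to sign, the ratio of $\kappa_i$ to $\rho_i$ is Coleman's $\mathcal L$-invariant of $f_i$ \cite{Col94}. So the right-hand side is a difference of two $\mathcal L$-invariants times a single period. We shall not use this.
\end{rmk}

\section{Interpolation over the Hecke algebra}

For a compact $p$-adic Lie group $\cK$, let $\Lambda(\cK)=\cO_L[[\cK]][1/p]$. This ring is Noetherian. If $\cK$ is torsion-free and pro-$p$, it has no zero-divisors \cite{Neu}, so finitely generated modules have a rank, which is an integer. In general we put $\rk_\cK=\rk_H/[\cK:H]$, for any open torsion-free pro-$p$ subgroup $H$. We use freely the duality between finitely generated $\Lambda(\cK)$-modules and admissible Banach representations \cite{ST}.

\subsection{Completed cohomology}\label{sect:completed}

Let $G=\PGL_2(\Qp)$, $K=\PGL_2(\Zp)$ and $\Gamma=\PGL_2(\ZZ)$. The completed cohomology of tame level one is
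\[ \wH=H^1\bigl(\Gamma,C(K,L)\bigr). \]
For even $r>0$, put $W_r=\Sym^r\otimes\det^{-r/2}$. We recall two results of Emerton \cite[\S\S2, 4]{Em}, the second combined with the Eichler--Shimura isomorphism.
\begin{itemize}
\item The space $\wH$ is an admissible unitary Banach representation of $G$. It has a commuting action of the Hecke operators $T_m$ for $p\nmid m$, which preserves the unit ball.
\item The smooth representation $\varinjlim_H\Hom_H(W_r,\wH)$, where $H$ runs over compact open subgroups, is the classical cohomology with coefficients in $W_r$. Over $\Qpb$ it is a direct sum of irreducible infinite-dimensional representations $\pi_{f,p}$. Here $f$ is a cuspidal or Eisenstein eigenform of weight $r+2$, $p$-power level and trivial character. Each such cuspidal newform occurs exactly once, and $T_m$ acts on $\pi_{f,p}$ by $a_m(f)m^{-r/2}$.
\end{itemize}

Let $\cM$ be the dual of $\wH$, and $\cM_2$ the dual of the representation $\wH\htimes\wH$ of $G\times G$.

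\begin{proposition}\label{prop:rank}
There is an open torsion-free pro-$p$ subgroup $H\subset K$ such that $\cM_2$ is a torsion-free $\Lambda(H\times H)$-module of rank $d_p^2$, where
\[ d_2=1,\qquad d_3=2,\qquad d_p=(p^2-1)/12\quad(p\ge5). \]
\end{proposition}

\begin{proof}
We first find a torsion-free pro-$p$ subgroup $H$ of index $12d_p$. For $p\ge5$ we take the pro-$p$ Iwahori subgroup, and for $p=3$ the principal congruence subgroup of level 3. For $p=2$ we take the image of
\[ \{\gamma\in\GL_2(\ZZ_2):\gamma\equiv1\bmod2,\ \det\gamma\equiv1\bmod4\}. \]
This is a pro-2 group of index 12 which contains the scalars. Its elements have trace $2\bmod4$, whereas an involution in $\PGL_2$ has trace 0. So $H$ is torsion-free.

For $x\in\Gamma\backslash K/H$, the group $\Gamma_x=\Gamma\cap xHx^{-1}$ is torsion-free. Since $\Gamma$ is virtually free of Euler characteristic $-1/12$, it follows that $\Gamma_x$ is free of rank $m_x=1+[\Gamma:\Gamma_x]/12$. Shapiro's lemma gives $\wH=\bigoplus_xH^1(\Gamma_x,C(xH,L))$, and dually
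\[ \cM=\bigoplus_x\ker\left(\Lambda(H)^{m_x}\to\Lambda(H)\right). \]
The maps here are non-zero, since $\Gamma_x$ acts non-trivially on $xH$. So $\cM$ is torsion-free, of rank $\sum_x(m_x-1)=[K:H]/12=d_p$.

There are thus injections $\Lambda(H)^{d_p}\to\cM\to\Lambda(H)^{d_p}$. Their completed tensor squares are again injective, and this gives the result for $\cM_2$.
\end{proof}

The unit ball of $\cM$ is finitely generated over $\cO_L[[K]]$, so its endomorphism ring is compact for the topology of pointwise convergence.

\begin{definition}
For $p\nmid m$, put $t_m=T_m/m$. We let $\TT$ be the closure of the $\cO_L$-span of the $t_m$ in this endomorphism ring.
\end{definition}

By the Hecke relations, $\TT$ is a commutative ring. Each eigenform $f$ as above, of weight $k$, gives a continuous character $x_f:\TT\to\Qpb$, with $x_f(t_m)=a_m(f)m^{-k/2}$. The ring $\TT\htimes\TT$ acts on $\wH\htimes\wH$ and on $\cM_2$, commuting with $G\times G$. For $\Phi\in(\TT\htimes\TT)[1/p]$, we write $\Phi(f_1,f_2)=(x_{f_1}\otimes x_{f_2})(\Phi)$.

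\subsection{The element $\Phi$}

\begin{theorem}[Theorem \ref{thm:C}]
There exists $\Phi\in(\TT\htimes\TT)[1/p]$ such that
\[ \Phi(f_1,f_2)=\{f_1^\natural,f_2^\natural\} \]
for all cuspidal newforms $f_1,f_2$ of weights $\ge4$ and level 1 or $\Gamma_0(p)$. It has properties \textup{(i)} and \textup{(ii)} of Theorem \ref{thm:C}.
\end{theorem}

\begin{proof}
Let $\TT^*$ be the Banach space of continuous $\cO_L$-linear maps $\TT\to L$. Suppose $\xi$ is a linear combination of forms $f^\natural$, with $f$ cuspidal of level one. Decomposing into eigenforms, we find $x_\xi\in\TT^*$ with $x_\xi(t_m)=a_m(\xi)$ for all $m$ prime to $p$. Since the $t_m$ span a dense submodule of $\TT$, this condition determines $x_\xi$, and $\|x_\xi\|=\|\xi\|$.

By Lemma \ref{lem:dense}, the map $\xi\mapsto x_\xi$ extends to an isometric embedding $V\to\TT^*$. It sends $f^\natural$ to $x_f$ for newforms of level $p$ as well as of level one, since the two functionals agree on every $t_m$.

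As $L$ is discretely valued, the closed subspace $V\subset\TT^*$ has a closed complement. So $\{\ ,\ \}$ extends to a bounded bilinear form on $\TT^*$. By duality \cite{ST}, such a form is an element $\Phi$ of $(\TT\htimes\TT)[1/p]$. Property (i) follows from Proposition \ref{prop:nonzero} and Lemma \ref{lem:dense}, and property (ii) from Theorem \ref{thm:recip}.
\end{proof}

\section{Counting algebraic vectors}\label{sect:count}

In this section, implied constants may depend on the measure or module under consideration, but not on $r$.

\subsection{Interpolating in the weight}

Let $H_0$ be the principal congruence subgroup of $\SL_2(\Zp)$ of level $p^m$, for some $m\ge2$. We regard it as an open subgroup of $G$. It acts on $W_r$, identified with the polynomials in $z$ of degree $\le r$, by
\[ (\gamma Q)(z)=(bz+d)^r\,Q(\gamma\cdot z),\qquad \gamma\cdot z=\frac{az+c}{bz+d},\qquad \gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}. \]
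The same formula defines an action on the Tate algebra $L\langle z\rangle$ for every $r\in\Zp$. We combine this interpolation with evaluation at a point, as in \cite[\S4]{JLZ}; the point there is fixed by a torus, whereas ours has trivial stabiliser.

For odd $p$, the next result is contained in \cite[Theorem 1.4]{Fu}. The first step of our proof is a form of the faithfulness theorem of Ardakov--Wadsley \cite{AW}, and the use of compactness of $\Zp$ follows Fu.

\begin{proposition}\label{prop:kernel}
Let $\mu\in\Lambda(H_0\times H_0)$ be non-zero. Then the kernel of $\mu$ on $W_r\boxtimes W_r$ has dimension $O(r)$.
\end{proposition}

\begin{proof}
We regard $\mu$ as a measure, and use multi-indices $i=(i_1,i_2)$. By Taylor's formula, $\mu$ acts on polynomials in $z_1,z_2$ as the differential operator $\cD_r=\sum_i\beta_{i,r}\,\partial^i$, where
\[ \beta_{i,r}=\frac1{i_1!\,i_2!}\int\prod_{\nu=1,2}(b_\nu z_\nu+d_\nu)^r(\gamma_\nu\cdot z_\nu-z_\nu)^{i_\nu}\,d\mu(\gamma_1,\gamma_2)\ \in L\langle z_1,z_2\rangle. \]
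These coefficients are defined for all $r\in\Zp$, and are continuous in $r$. Since $\gamma\cdot z\equiv z\bmod p^2$, their Gauss norms satisfy $|\beta_{i,r}|\le Cp^{-|i|}$, with $C$ independent of $i$ and $r$.

For an operator $\sum\beta_i\partial^i$, define its \emph{norm} to be $\max_i|\beta_i|p^{|i|/2}$. Define its \emph{leading index} to be the lexicographically largest $i$ attaining the maximum.

We first show that $\cD_r\ne0$ for every $r\in\Zp$. Choose an integral $\tau\in\Qpb$ of degree $\ge3$ over $\Qp$. If $\cD_r=0$, then evaluating at $z_1=z_2=\tau$ shows that
\[ \int(b_1\tau+d_1)^r(b_2\tau+d_2)^r\,Q(\gamma_1\cdot\tau,\gamma_2\cdot\tau)\,d\mu=0 \]
for all polynomials $Q$. The map $\gamma\mapsto\gamma\cdot\tau$ is injective on $H_0$, since $\tau$ satisfies no quadratic equation over $\Qp$. By Kaplansky's non-archimedean Stone--Weierstrass theorem \cite{Kap}, the functions $Q(\gamma_1\cdot\tau,\gamma_2\cdot\tau)$ are therefore dense in the continuous functions on $H_0\times H_0$. The other factor of the integrand is nowhere zero. So $\mu=0$, a contradiction.

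The norm of $\cD_r$ is thus a positive continuous function of $r\in\Zp$, and so it is bounded below. As $|\beta_{i,r}|p^{|i|/2}\le Cp^{-|i|/2}$, the leading index $\ell=(\ell_1,\ell_2)$ of $\cD_r$ is bounded independently of $r$.

Now let $r$ be a large integer. Put $S=\{0,\dots,r\}^2$, and let $\mathcal E$ be the fraction field of $L\langle z_1,z_2\rangle$. The map $Q\mapsto(\partial^iQ)_{i\in S}$ is triangular on monomials, so it induces an isomorphism
\[ (W_r\boxtimes W_r)\otimes_L\mathcal E\cong\mathcal E^S. \]
Under this identification, a differential operator defines the linear form on $\mathcal E^S$ given by its coefficients with indices in $S$.

Differentiation does not increase Gauss norms. By the Leibniz rule, $\partial^a\circ\cD_r$ therefore differs from $\sum_i\beta_{i,r}\partial^{i+a}$ by an operator of smaller norm, and its leading index is $a+\ell$. Consider the linear forms defined by the $\partial^a\circ\cD_r$ with $a+\ell\in S$.

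These forms are independent over $\mathcal E$. Indeed, in a non-trivial linear combination, take the terms of greatest norm, and among them the one with largest leading index. At that index, its coefficient is strictly larger in absolute value than that of any other term.

We have found $(r+1-\ell_1)(r+1-\ell_2)$ independent linear forms, all vanishing on $\ker\mu$. Hence $\dim\ker\mu\le(\ell_1+\ell_2)(r+1)$.
\end{proof}

\subsection{Modules of arbitrary rank}

\begin{proposition}\label{prop:count}
Let $\cK$ be a compact open subgroup of $G\times G$, let $\chi$ be a character of $\cK$ of order $\le2$, and let $\cN$ be a finitely generated $\Lambda(\cK)$-module. Put $W=\chi\otimes(W_r\boxtimes W_r)$. Then
\[ \dim\Hom_{\Lambda(\cK)}(\cN,W)=\rk_\cK(\cN)\,(r+1)^2+O(r). \]
\end{proposition}

\begin{proof}
Choose $H_0$ with $H_0\times H_0\subset\cK$, and write $\Lambda_0=\Lambda(H_0\times H_0)$. If $\cN$ has rank 0, it is a quotient of a finite sum of modules $\Lambda_0/\Lambda_0\mu$ with $\mu\ne0$. The result then follows from Proposition \ref{prop:kernel}.

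In general, note that $\cK$ has no non-trivial finite normal subgroup, since open subgroups of $G\times G$ have trivial centraliser. By Ardakov--Brown \cite[Theorem A]{AB}, its Iwasawa algebra over the residue field of $L$ is therefore a prime ring. Saturating ideals and reducing, we see that $\Lambda(\cK)$ is prime as well. By Goldie's theorem, its ring of fractions $\mathcal Q$ is simple Artinian.

Hence $\mathcal Q\otimes\cN^a\cong\mathcal Q^b$ for some integers $a>0$ and $b\ge0$, with $b/a=\rk_\cK(\cN)$. Clearing denominators gives maps $\cN^a\to\Lambda(\cK)^b$ and $\Lambda(\cK)^b\to\cN^a$ whose cokernels have rank 0. Applying $\Hom(-,W)$ to both, and using the rank 0 case, we get $a\dim\Hom(\cN,W)=b\dim W+O(r)$.
\end{proof}

\section{Non-vanishing of central values}

\begin{theorem}[Theorems \ref{thm:A} and \ref{thm:B}]
With $d_p$ as in Proposition \ref{prop:rank}, we have
\[ \#\left\{(f_1,f_2)\in\cP_k:L(\tfrac12,g\times f_1\times f_2)=0\right\}\le\left(1-d_p^{-2}\right)\#\cP_k+O(k). \]
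\end{theorem}

\begin{proof}
Let $\cN=\cM_2/\Phi\cM_2$. This is dual to the kernel of $\Phi$ on $\wH\htimes\wH$. By Theorem \ref{thm:C}(i), the operator $\Phi$ is non-zero. Since $\cM_2$ is torsion-free, $\Phi\cM_2$ has rank at least 1 over the ring $\Lambda(H\times H)$ of Proposition \ref{prop:rank}. So the ratio
\[ \delta=\rk_\cK(\cN)/\rk_\cK(\cM_2), \]
which is independent of the compact open subgroup $\cK\subset G\times G$, satisfies $\delta\le1-d_p^{-2}$.

Let $\cK_1,\cK_2$ be compact open subgroups of $G$, with characters $\chi_1,\chi_2$ of order $\le2$. We apply Proposition \ref{prop:count} to $\cN$ and to $\cM_2$, and use the description of $\wH$ in \S\ref{sect:completed}. This gives
\begin{equation}\label{eq:types}
\sum_{\Phi(f_1,f_2)=0}\dim\pi_{f_1,p}^{\cK_1,\chi_1}\dim\pi_{f_2,p}^{\cK_2,\chi_2}
=\delta\sum_{f_1,f_2}\dim\pi_{f_1,p}^{\cK_1,\chi_1}\dim\pi_{f_2,p}^{\cK_2,\chi_2}+O(k),
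\end{equation}
where $f_1,f_2$ run over the eigenforms of weight $k$ occurring in $\wH$, and the superscripts denote eigenspaces.

It remains to isolate the newforms of level $p$. Let $J\subset G$ be the normaliser of an Iwahori subgroup $I$. For $\epsilon=\pm1$, let $\chi_\epsilon$ be the character of $J/I$ sending the non-trivial element to $\epsilon$. If $\pi$ is an irreducible infinite-dimensional smooth representation of $G$, then
\[ \dim\pi^{J,\chi_\epsilon}-\dim\pi^K \]
is 1 when $\pi$ is the unramified twist of the Steinberg representation with Atkin--Lehner eigenvalue $\epsilon$, and is 0 otherwise. Indeed, an unramified $\pi$ has $\dim\pi^I=2$, with both eigenvalues occurring, and all remaining $\pi$ have $\pi^I=0$.

Now take the alternating sum of the four cases of \eqref{eq:types} in which $(\cK_i,\chi_i)$ is $(J,\chi_{\epsilon_i})$ or $(K,1)$. The Eisenstein terms drop out, since they are principal series. Summing over the two choices of $(\epsilon_1,\epsilon_2)$ with $\epsilon_1\epsilon_2=s(g)$, we find
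\[ \#\{(f_1,f_2)\in\cP_k:\Phi(f_1,f_2)=0\}=\delta\,\#\cP_k+O(k). \]
By Theorem \ref{thm:C}(ii), the central value is non-zero for every other pair in $\cP_k$. This proves the inequality. For $p=2$ we have $d_p=1$, which gives Theorem \ref{thm:A}; for odd $p$ we have $d_p^{-2}=c_p$, which gives Theorem \ref{thm:B}.
\end{proof}

\end{document}
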